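\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\LL{\mathcal{L}}
\newcommand\QQ{\mathcal{Q}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fp{\mathfrak{p}}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\title{Torus actions on very exotic spheres}
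\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a torus acting smoothly and effectively on a very exotic $n$-sphere has rank $o(n)$. A homotopy sphere is called very exotic when it bounds no parallelisable manifold.

Every other homotopy $n$-sphere admits an action of rank at least $(n+1)/4$, so in high dimensions the boundaries of parallelisable manifolds are characterised among homotopy spheres by their symmetry. More precisely, we bound the rank by $(2f+12)\log_2 n+3$, where $f$ is the Adams--Novikov filtration of the sphere. We also show that rank $\sqrt{n/2}-1$ occurs for infinitely many $n$.

The proof lifts the framed bordism class of the sphere to a map between the fixed point diagrams of two representation spheres, and studies such maps using the combinatorics of the weights. The sublinear bound then comes from the nilpotence theorem.
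\end{abstract}

\maketitle

\section{Introduction}

\subsection{Homotopy spheres and their toral symmetry}

Let $\Sigma$ be a homotopy $n$-sphere with $n\geq5$. All actions in this paper are smooth.

\begin{definition}
The \emph{toral degree of symmetry} $\tor(\Sigma)$ is the largest rank of a torus acting effectively on $\Sigma$. Equivalently, it is the largest rank of the isometry group of a Riemannian metric on $\Sigma$.
\end{definition}

One always has $\tor(\Sigma)\leq(n+1)/2$. If $\Sigma$ bounds a parallelisable manifold, then it is standard or the link of a Brieskorn polynomial with at most two non-quadratic terms, and so $\tor(\Sigma)\geq(n+1)/4$; see \cite{Bri,H-H1}. The remaining homotopy spheres are called \emph{very exotic} \cite{Sc2}. They include all exotic spheres of even dimension \cite{K-M}. The problem of how symmetric they can be goes back to W.-C.~Hsiang and W.-Y.~Hsiang \cite{H-H2}. For tori the basic question is the following.

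\begin{problem}\label{prob}
Can the toral degree of symmetry of very exotic spheres grow linearly with the dimension?
\end{problem}

We show that it cannot.

\begin{theorem}\label{thm:main}
For every $0<\varepsilon\leq1/4$ there is an $n_0$ such that a homotopy sphere $\Sigma$ of dimension $n\geq n_0$ bounds a parallelisable manifold if and only if $\tor(\Sigma)\geq\varepsilon n$. In particular, if $n\geq n_0$ is even and $\tor(\Sigma)\geq\varepsilon n$, then $\Sigma$ is diffeomorphic to $S^n$.
\end{theorem}

Theorem \ref{thm:main} is a consequence of an inequality which holds in all dimensions. A stable framing $\varphi$ of $\Sigma$ determines a class $[\Sigma,\varphi]\in\pi_n^s$, and $\Sigma$ is very exotic exactly when all these classes are non-zero. In that case let $f(\Sigma)<\infty$ be the largest of their Adams--Novikov filtrations.

\begin{theorem}\label{thm:bound}
Let $\Sigma$ be a very exotic $n$-sphere and $f=f(\Sigma)$. For every integer $k\geq0$,
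\[
\tor(\Sigma)\leq(2f+12)k+\frac{n}{2^{k+1}}+3 .
\]
In particular, $\tor(\Sigma)\leq(2f+12)\log_2n+3$.
\end{theorem}

No assumption is made on the isotropy groups or on the existence of fixed points.

\subsection{Background and an application}

The \emph{degree of symmetry} of $\Sigma$ is the largest dimension of a compact Lie group acting effectively on it. In high dimensions W.-Y.~Hsiang \cite{Hs} bounded it by about $n^2/8$ for exotic spheres, and the Hsiangs \cite{H-H2} by about $n^2/16$ for very exotic spheres; see also Straume \cite{St}. These results concern large non-abelian groups.

Lawson and Yau \cite{L-Y} proved that if $\Sigma$ does not bound a spin manifold, then the only compact connected groups acting effectively on it are tori, of rank at most $(n+1)/2$. Schultz \cite{Sc1,Sc2} found obstructions in stable homotopy theory to actions of cyclic groups and tori on particular very exotic spheres. His approach was recently refined by Kuhn, Quigley and Wang \cite{K-Q-W}, who lift the class of a sphere with a $\Z/p$-action to an equivariant stable stem. Proposition \ref{prop:lift} below is a statement of this kind for tori. As far as we know, no sublinear bound valid for all very exotic spheres was previously available.

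In the other direction, actions on very exotic spheres have been constructed by Bredon \cite{Br1}, Schultz \cite{Sc2}, Botvinnik and Quigley \cite{Bo-Q}, and Bauer and Quigley \cite{Ba-Q}. Whether every exotic sphere admits a non-trivial circle action is an open question, which we do not address.

To pass from Theorem \ref{thm:bound} to Theorem \ref{thm:main} we use the following form of the nilpotence theorem of Devinatz, Hopkins and Smith \cite{D-H-S}.

\begin{theorem}[{Hopkins and Smith; see \cite[\S3.5]{Ho} and \cite[\S2]{Bu}}]\label{thm:HS}
Let $g(n)$ be the largest Adams--Novikov filtration of a non-zero element of $\pi_n^s$. Then $g(n)=o(n)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $k$ with $2^{-k}\leq\varepsilon$. If $\Sigma$ is very exotic, then Theorem \ref{thm:bound} gives $\tor(\Sigma)\leq(2g(n)+12)k+\varepsilon n/2+3$, which is less than $\varepsilon n$ for large $n$. Otherwise $\tor(\Sigma)\geq(n+1)/4$, as recalled above.
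\end{proof}

This argument gives no explicit value for $n_0$. For spheres of known filtration, however, Theorem \ref{thm:bound} is explicit and much stronger.

\begin{example}
For a prime $p\geq5$ and $t\geq1$, the element $\beta_t\in\pi_n^s$, where $n=2t(p^2-1)-2p$, has Adams--Novikov filtration $2$ \cite{M-R-W}. A homotopy sphere $\Sigma$ representing $\beta_t$ therefore has $\tor(\Sigma)\leq16\log_2n+3$. A compact Lie group of rank $r$ has dimension at most $4r^2$, so the degree of symmetry of $\Sigma$ is $O(\log^2n)$.
\end{example}

\subsection{The outline of the proof of Theorem \ref{thm:bound}}

Knapp \cite{Kn} showed that the torus transfer raises Adams--Novikov filtration by the rank of the torus. This suggests that the orbits of large dimension contribute to $[\Sigma,\varphi]$ only in high filtration. Our task is to show that the contributions of the small orbits cancel.

After passing to a subtorus $T$ of corank at most $3$, the fixed set has dimension at least $4$. Let $V$ be the tangent representation at a fixed point. We organise the fixed sets of subtori by the \emph{flats} of $V$, the rational subspaces spanned by weights. In Section \ref{s:comb} we call $V$ \emph{$s$-ordinary} if every small flat can be enlarged by adding just one line of weights. If $V$ is not $s$-ordinary, then restricting to a subtorus of small corank halves the number of such lines. This is the source of the logarithm. If $V$ is $s$-ordinary, then the small flats can be grouped into cubes whose top vertices have dimension at least $s$ (Proposition \ref{prop:cubes}).

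We use these cubes twice. First they show that the tangent bundle of $\Sigma$ becomes trivial over the small strata after adding copies of $V$ (Proposition \ref{prop:trivial}). It follows that $[\Sigma,\varphi]$, for a suitable $\varphi$, is the underlying class of a map of fixed point diagrams $S^{V\oplus W}\to S^W$, where $W$ is a multiple of $V$ (Proposition \ref{prop:lift}). It is essential here that $W$ has no weights besides those of $V$. Because of this, the cubes also show that every such map has Adams--Novikov filtration at least $s-6$ (Theorem \ref{thm:filtration}).

\subsection{The sharpness of the bounds}

The bound $o(n)$ cannot be replaced by $o(\sqrt n)$.

\begin{theorem}\label{thm:lower}
Let $p\geq7$ be prime and $n=2(p^2-p-1)^2$. There is a very exotic $n$-sphere $\Sigma$ with $\tor(\Sigma)\geq\sqrt{n/2}-1$.
\end{theorem}

It is expected that $g(n)\leq n^{1/2+o(1)}$; see \cite[Conjecture 2.2]{Bu} for the version at a fixed prime. If so, then Theorems \ref{thm:bound} and \ref{thm:lower} show that $1/2$ is the correct exponent in Problem \ref{prob}. We do not know whether the logarithm in Theorem \ref{thm:bound} can be removed.

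Section \ref{s:prelim} sets up fixed point diagrams and the commutative algebra we need, and Section \ref{s:comb} contains the combinatorics. Sections \ref{s:tangent} and \ref{s:maps} give the two applications of the cubes, and the latter ends with the proof of Theorem \ref{thm:bound}. Theorem \ref{thm:lower} is proved in the appendix.

\section{Preliminaries}\label{s:prelim}

In this section $T$ is a torus with character lattice $\Lambda$, and $V$ is an orthogonal representation of $T$ with finite kernel.

\subsection{Directions and flats}

Fix a decomposition $V=\R^j\oplus\bigoplus L_\alpha$, where the $L_\alpha$ are complex lines with non-zero characters $\alpha\in\Lambda$, the \emph{weights} of $V$.

\begin{definition}
A \emph{direction} is a line in $\Lambda\otimes\Q$ spanned by a weight. A \emph{flat} is a subspace of $\Lambda\otimes\Q$ spanned by directions. We write $\top$ for the largest flat, which is $\Lambda\otimes\Q$ itself.
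\end{definition}

For a flat $F$ let $H_F\subseteq T$ be the subtorus annihilated by $F\cap\Lambda$, and put $T_F=T/H_F$. For a $T$-space $Y$ let $Y_F=Y^{H_F}$. Thus $V_F=\R^j\oplus\bigoplus_{\alpha\in F}L_\alpha$. We have $V_E\cap V_F=V_{E\wedge F}$, where $E\wedge F$ is the span of the directions common to $E$ and $F$. For a direction $x$ put $V(x)=\bigoplus_{\alpha\in x}L_\alpha$.

The finite connected \emph{covers} $T'\to T$ correspond to the lattices $\Lambda\subseteq\Lambda'\subset\Lambda\otimes\Q$, and form a directed set. Passing to a cover changes neither the flats nor the spaces $Y_F$. If a flat $G$ is a direct sum of flats $G_i$, then $T'_G=\prod T'_{G_i}$ for a cofinal set of covers.

\subsection{Fixed point diagrams}

Let $\LL$ be a set of flats. An \emph{$\LL$-diagram} of pointed spaces or spectra is a presheaf, in the $\infty$-categorical sense, on the topological category of the orbits $T/H_F$ with $F\in\LL$. It consists of objects $Y_F$ with $T_F$-actions, and coherent equivariant maps $Y_F\to Y_G$ for $F\subseteq G$. A map of diagrams is an equivalence if it is a non-equivariant equivalence at each $F$. The fixed sets of a pointed $T$-space form an $\LL$-diagram. We omit the suspension spectrum functor from the notation.

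The free diagram on a $T_F$-object $A$ has the value $A$ at the flats containing $F$, and is trivial elsewhere. The bar resolution by free diagrams gives
\begin{equation}\label{eq:tot}
\Map_\LL(Y,Z)\simeq\Tot\Bigl([q]\mapsto\prod_{F_0\subseteq\dots\subseteq F_q}\Map(Y_{F_0},Z_{F_q})^{hT_{F_q}}\Bigr).
\end{equation}
If $G$ is a maximal element of $\LL$ and $\partial Y_G$ is the homotopy colimit of the $Y_F$ with $F\in\LL$ and $F\subsetneq G$, then there is a homotopy cartesian square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
\Map_\LL(Y,Z)&\longrightarrow&\Map(Y_G,Z_G)^{hT_G}\\
\downarrow&&\downarrow\\
\Map_{\LL\setminus\{G\}}(Y,Z)&\longrightarrow&\Map(\partial Y_G,Z_G)^{hT_G}.
\end{array}
\end{equation}
For $1\leq t\leq\dim T$ let $\LL_t$ be the set of flats of dimension less than $t$, and put
\[
\LL_t^+=\LL_t\cup\{\top\},\qquad Y^{<t}=\hocolim_{F\in\LL_t}Y_F .
\]
For a $T$-space $Y$, the construction of \cite{El} gives a $T$-CW complex $\widetilde Y_t\to Y$ with isotropy groups among the $H_F$, $F\in\LL_t$, such that the map is an equivalence of $\LL_t$-diagrams. Its underlying space with $T$-action is a model for $Y^{<t}$.

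\subsection{Landweber flat modules}

For a prime $p$ let $v_{p,h}\in MU^*$ be the coefficient of $z^{p^h}$ in the $p$-series $[p](z)$, and let $\fa_{p,h}=(v_{p,0},\dots,v_{p,h-1})$, so that $\fa_{p,0}=0$. A graded $MU^*$-module $M$ is \emph{Landweber flat} \cite{La} if $v_{p,h}$ acts injectively on $M/\fa_{p,h}M$ for all $p$ and all $h\geq0$. Examples are free modules and the coefficient ring $K^*$ of complex $K$-theory.

Call a map of Landweber flat modules \emph{pure} if it is injective modulo every $\fa_{p,h}$. By the snake lemma the cokernel of a pure map is Landweber flat. If $M$ is Landweber flat, then so is the graded power series module $M[[z]]$. For $N\neq0$, multiplication by $[N](z)$ on $M[[z]]$ is pure. Indeed, its leading coefficient modulo $\fa_{p,h}$ is $N$ if $h=0$, and a unit times a power of $v_{p,h}$ if $h>0$. (Compare the treatment of classifying spaces in \cite{R-W-Y}.)

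For a flat $F$ let $z_1,\dots,z_d$ be the Euler classes of a basis of $F\cap\Lambda$, and put $M[[F]]=M[[z_1,\dots,z_d]]$. This is a module over $MU^*[[F]]=MU^*(BT_F)$. Let $e_F$ be the Euler class of $\bigoplus_{\alpha\in F}L_\alpha$. Since $e_E$ divides $e_F$ for $E\subseteq F$, we have a cochain complex $P_F(M)$ with
\[
P_F(M)^q=\prod_{F_0\subsetneq\dots\subsetneq F_q=F}e_{F_0}M[[F]]
\]
and the usual alternating differential. It is the homotopy fibre of the map from $e_FM[[F]]$ to the derived limit of the $e_EM[[F]]$ over $E\subsetneq F$. Let $P^t(M)$ be defined like $P_\top(M)$, but using only chains in $\LL_t^+$.

The next lemma is a version of the depth argument of Atiyah \cite[Lecture 7]{At2} and Bredon \cite{Br3}.

\begin{lemma}\label{lem:depth}
Let $M$ be Landweber flat.
\begin{enumerate}
\item[(a)] The cohomology of $P_F(M)$ is concentrated in degree $\dim F$, and is Landweber flat.
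\item[(b)] The cohomology of $P^t(M)$ is concentrated in degree $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $d=\dim F$, $A=MU^*[[F]]$ and $P=P_F(MU^*)$. Then $P$ is a complex of finitely generated free $A$-modules in degrees $0,\dots,d$, and $P_F(M)=P\otimes_AM[[F]]$.

Given a prime ideal $\fp\subset A$, let $F'$ be the span of the weights $\alpha\in F$ with $e(L_\alpha)\in\fp$. Suppose that $F'\neq F$. For every flat $E\subseteq F$ we have $e_EA_\fp=e_{E\wedge F'}A_\fp$. So the diagram $E\mapsto e_EA_\fp$ on the proper subflats of $F$ is the derived right Kan extension of its restriction to the subflats of $F'$. Its derived limit is therefore $e_{F'}A_\fp=e_FA_\fp$, and $P_\fp$ is acyclic.

Now suppose that $F'=F$. The characters whose Euler class lies in $\fp$ form a subgroup of $F\cap\Lambda$. This subgroup contains $N(F\cap\Lambda)$, for an integer $N>0$ independent of $\fp$, because there are only finitely many weights. Hence $[N](z_i)\in\fp$ for all $i$.

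It follows that $P$ becomes acyclic, and hence contractible, after inverting any one of the $[N](z_i)$. So multiplication by some power $y_i$ of $[N](z_i)$ is null-homotopic on $P$.

The modules $M_0=M$ and $M_i=M_{i-1}[[z_i]]/y_i$ are Landweber flat, since at each stage multiplication by $y_i$ is pure. Let $\fa=\fa_{p,h}$ and
\[
B_i=M[[F]]/(\fa,y_1,\dots,y_i)=(M_i/\fa M_i)[[z_{i+1},\dots,z_d]].
\]
Then $y_{i+1}$ is injective on $B_i$ with cokernel $B_{i+1}$, and it acts as zero on $H^*(P\otimes_AB_i)$. So the connecting map $H^{q-1}(P\otimes_AB_{i+1})\to H^q(P\otimes_AB_i)$ is onto. Thus $H^q(P\otimes_AB_0)$ is a quotient of $H^{q-d}(P\otimes_AB_d)$, and vanishes for $q<d$.

We have shown that $P_F(M)$ is exact below degree $d$ modulo every $\fa_{p,h}$. By induction on $q<d$, the map from the cokernel in degree $q$ to the term in degree $q+1$ is pure. So the last cokernel is Landweber flat.

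(b) Consider the complex with terms $\prod e_{F_0}M[[\top]]$, taken over all chains $F_0\subsetneq\dots\subsetneq F_q$ of flats. It is quasi-isomorphic to $e_\top M[[\top]]$, because $\top$ is the largest flat. Hence $P^t(M)$ is quasi-isomorphic to its subcomplex supported on the chains with $\dim F_q\geq t$. Filtering by $F_q$ gives subquotients $P_F(M')$, where $\dim F\geq t$ and $M'$ is a power series module over $M$. By (a) there is no cohomology below degree $t$, and $P^t(M)$ has no terms above degree $t$.
\end{proof}

We write $K_T^*$ and $KO_T^*$ for the representable $K$-theories of the Borel construction.

\begin{corollary}\label{cor:KO}
For $1\leq t\leq\dim T-3$, the map $KO_T^*(S^V,(S^V)^{<t+3})\to KO_T^*(S^V,(S^V)^{<t})$ is zero.
\end{corollary}

\begin{proof}
By the Thom isomorphism, the homotopy colimit spectral sequence for $K_T^*(S^V,(S^V)^{<t})$ has $E_2$-term $H^*(P^t(K^*))$, shifted by $j$. By Lemma \ref{lem:depth}\,(b) these $K$-groups are concentrated in degrees congruent to $j+t$ modulo $2$. So the map which lowers $t$ by one is zero in complex $K$-theory. Since $K$ is the cofibre of $\eta$ on $KO$, its image in real $K$-theory consists of multiples of $\eta$. The claim follows because $\eta^3=0$ in $KO^*$.
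\end{proof}

\section{Ordinary representations}\label{s:comb}

A direction $x\subseteq G$ is a \emph{coloop} of the flat $G$ if the other directions in $G$ do not span $G$. Equivalently, $x$ belongs to no minimal linearly dependent set of directions in $G$. Let $Z(G)$ be the span of the directions in $G$ which are not coloops. It contains no coloop of $G$, and $G\subseteq G'$ implies $Z(G)\subseteq Z(G')$.

If $x$ is a coloop of $G'$ and $G\subseteq G'$ is a flat, then the directions in $G+x$ are just $x$ and those in $G$. To see this, apply the projection of $G'$ which kills $x$ and fixes the other directions. In particular $Z(G+x)=Z(G)$.

\begin{definition}
Let $s\geq1$. We call $V$ \emph{$s$-ordinary} if for every flat $X$ with $\dim X\leq2s-2$ there is a direction $x\not\subseteq X$ which is a coloop of $X+x$.
\end{definition}

This forces $\dim T\geq2s-1$. The following halving argument is of a kind familiar from rank bounds for Sylvester--Gallai configurations; compare \cite{S-S}.

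\begin{lemma}\label{lem:halve}
Suppose that $V$ has $m$ directions and that $\dim T>(2s-2)k+m/2^k$ for some integer $k\geq0$. Then the restriction of $V$ to some subtorus is $s$-ordinary.
\end{lemma}

\begin{proof}
If $V$ is not $s$-ordinary, there is a flat $X$ with $\dim X\leq2s-2$ such that each flat $X+x\neq X$ contains at least two directions outside $X$. These flats correspond to the directions of $V|_{H_X}$, so the latter has at most $m/2$ directions. If no restriction were $s$-ordinary, then $k$ such steps would give a torus of rank greater than $m/2^k$ with at most $m/2^k$ directions. This is impossible, since the kernel is finite.
\end{proof}

\begin{definition}
Let $G_\emptyset$ be a flat and $D$ a set of directions outside $G_\emptyset$. For $I\subseteq D$ put $G_I=G_\emptyset+\sum_{x\in I}x$. If every $x\in D$ is a coloop of $G_D$, then we call $\{G_I\mid I\subseteq D\}$ a \emph{cube} with \emph{top} $G_D$.
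\end{definition}

In this situation the poset of subflats of $G_D$ is the product of the poset of subflats of $G_\emptyset$ with the poset of subsets of $D$. We construct cubes from a decision tree, as one constructs matchings in discrete Morse theory \cite{Fo}.

\begin{proposition}\label{prop:cubes}
If $V$ is $s$-ordinary, then there are cubes $\QQ_1,\QQ_2,\dots$, finite in number, such that
\begin{enumerate}
\item[(a)] every flat of dimension less than $s$ lies in exactly one of them;
\item[(b)] the top of each has dimension at least $s$;
\item[(c)] if $G\in\QQ_a$ and $G'\in\QQ_b$ have dimension less than $s$ and $G\subseteq G'$, then $a\leq b$.
\end{enumerate}
\end{proposition}

\begin{proof}
For every flat $X$ with $\dim X\leq2s-2$ choose a direction $x(X)\not\subseteq X$ which is a coloop of $X+x(X)$. Given a flat $G$, put $X_0=0$ and define, for $i=1,\dots,s$,
\[
x_i=x(X_{i-1}),\qquad G^i=G+x_1+\dots+x_i,\qquad Z_i=Z(G^i),\qquad X_i=X_{i-1}+x_i+Z_i .
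\]
If all $s$ steps are defined, we call $(Z_1,\dots,Z_s)$ the \emph{history} of $G$. Since $X_i\subseteq G^i$, every flat of dimension less than $s$ has a history. The history determines the $x_i$, which are distinct, and the set
\[
D=\{x_i\mid x_i\not\subseteq Z_i\}=\{x_i\mid x_i\text{ is a coloop of }G^i\}.
\]

Let $x_i\in D$. Adding $x_i$ to the directions of $G$, or removing it, gives the set of directions of another flat. This flat has the same history as $G$. Indeed, for $l\geq i$ the flat $G^l$ is unchanged. For $l<i$ it changes only by the coloop $x_i$ of the larger flat $G^i$, so $Z_l$ is unchanged.

By repeating this operation we see that $G$ lies in a cube $\{G_I\mid I\subseteq D\}$, where $G_\emptyset$ is spanned by the directions in $G$ which are not in $D$. All members of this cube have the same history, and so determine the same cube. We take the cubes determined by the flats of dimension less than $s$. They satisfy (a).

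For (b), apply the construction to $G=G_\emptyset$ and put $\rho_i=\dim(G+X_i)-\dim X_i$. This sequence is non-increasing and non-negative, and $\rho_0=\dim G$. Suppose that $x_i\notin D$. Then $x_i$ is not a coloop of $X_i\supseteq Z_i$, whereas it is a coloop of $X_{i-1}+x_i$. Hence $X_i\supsetneq X_{i-1}+x_i$. Both of these flats have sum $G^i$ with $G$, so $\rho_i<\rho_{i-1}$. Therefore $s-|D|\leq\dim G_\emptyset$, which is (b).

For (c), order the cubes lexicographically by $(\dim Z_1,\dots,\dim Z_s,\dim G_\emptyset)$, breaking ties arbitrarily. Let $G\subseteq G'$. If their histories agree before step $i$, then $x_i=x_i'$ and so $Z_i\subseteq Z_i'$. If their histories are equal, then $G_\emptyset\subseteq G'_\emptyset$. So the tuple of $G$ is at most that of $G'$, with equality only if they lie in the same cube.
\end{proof}

\section{The tangent bundle}\label{s:tangent}

Throughout this section $T$ acts with finite kernel on a homotopy $n$-sphere $\Sigma$, the fixed set has dimension $j\geq4$, and the tangent representation $V$ at a fixed point is $s$-ordinary for some $s\geq7$.

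By Smith theory \cite[Chapter III, \S10]{Br2} each $\Sigma_F$ is an integral homology sphere of dimension $\dim V_F$. Take one fixed point as base point, and let $\kappa\colon\Sigma\to S^V$ be the collapse onto a small invariant disc around another. Then every $\kappa_F\colon\Sigma_F\to S^{V_F}$ is a homology equivalence.

\subsection{Triviality over the small flats}

For $c\geq1$ let $\xi_c=\tau_\Sigma\oplus(c-1)V$, where $\tau_\Sigma$ is the tangent bundle. Its fibre at the base point is $cV$.

\begin{proposition}\label{prop:trivial}
After replacing $T$ by a cover, there is a $c$ such that the pullback of $\xi_c$ to $\widetilde\Sigma_{s-2}$ is equivariantly isomorphic to the product bundle with fibre $cV$.
\end{proposition}

\begin{proof}
\emph{Step 1: the obstruction complex.} Let $B=BSO(cV)$, with $T$ acting on $SO(cV)$ by conjugation. A \emph{class} modulo a flat $F$ is the image in $(\top/F)/\pm1$ of a weight or of $0$. The classes $\chi$ index the isotypical summands $V_{F,\chi}$ of $V|_{H_F}$, and
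\[
B_F=\prod_\chi BC_{F,\chi},\qquad C_{F,0}=SO(cV_F),\qquad C_{F,\chi}=U(cV_{F,\chi})\quad\text{for }\chi\neq0 .
\]
This is the base component of the $H_F$-fixed set of the classifying space for oriented $T$-bundles. Each $\Sigma_F$ is connected, so $\xi_c$ is classified by a pointed map of diagrams $\Sigma\to B$. We must make this map null-homotopic on $\LL_{s-2}$.

Each $B_F$ is simply connected, so by \eqref{eq:tot} the map $\kappa$ induces equivalences $\Map_\LL(S^V,B)\simeq\Map_\LL(\Sigma,B)$. Write $V=\R^j\oplus V'$ and $Y_i=\Map_{\LL_{i+1}}(S^{V'},B)$, with $Y_{-1}=*$. We obtain compatible elements
\[
\omega_i\in\colim\pi_j(Y_i),
\]
where all colimits in this proof are over $c$ and over the covers of $T$. We need to show that $\omega_{s-3}=0$.

Let $N_F=S^{V'_F}/\bigcup_{E\subsetneq F}S^{V'_E}$, with $N_0=S^0$. The union is the homotopy colimit of its terms, as they are closed under intersection. So by \eqref{eq:square} the fibre of $Y_q\to Y_{q-1}$ is the product of the spaces $\Map(N_F,BC_{F,\chi})^{hT_F}$ over the pairs $(F,\chi)$ with $\dim F=q$. Fix $i\leq s-3$, and for $q\leq i+1$ put
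\[
A(F,\chi)=\colim\pi_{j+i-\dim F}\Map(N_F,BC_{F,\chi})^{hT_F},\qquad A^q=\bigoplus_{\dim F=q}\ \bigoplus_\chi A(F,\chi).
\]
These are homotopy groups in degrees at least $3$. The first differential of the tower $(Y_q)$ makes $A^\bullet$ a complex of abelian groups. Its component $A(F,\chi)\to A(F',\chi')$ vanishes unless $F\subset F'$ and $\chi'$ is the image of $\chi$. In that case it is induced by the connecting map $N_{F'}\to S^1\wedge N_F$, the projection $T_{F'}\to T_F$ and the inclusion $C_{F,\chi}\subseteq C_{F',\chi'}$.

If $\omega_{i-1}=0$, then $\omega_i$ comes from an element of $A^i$. This element is a cocycle because $\omega_i$ lifts to $\omega_{i+1}$, and if it is a coboundary then $\omega_i=0$. By induction it suffices to prove that $A^\bullet$ is exact at $A^i$.

\emph{Step 2: blocks.} Consider a pair $(F,\chi)$ with $\dim F\leq i+1$. Let $\alpha$ be a weight representing $\chi$, or $\alpha=0$ if $\chi=0$. The flat $G=F+\Q\alpha$ has dimension less than $s$. So it lies in one of the cubes $\QQ_a$ of Proposition \ref{prop:cubes}, with set of directions $D$, say. Put
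\[
D'=\{x\in D\mid x\subseteq F\text{ or }x\not\subseteq G\}.
\]
Let $F_\emptyset$ be the span of the directions in $F$ which are not in $D$. For $I\subseteq D'$ let $F_I=F_\emptyset+\sum_{x\in I}x$, and let $\chi_I$ be the class of $\alpha$ modulo $F_I$. We call the set of pairs $(F_I,\chi_I)$ the \emph{block} of $(F,\chi)$.

If $\chi\neq0$, then $\chi_I\neq0$ and the summand $V_{F_I,\chi_I}$ is independent of $I$. To see this, let $\pr$ be the projection of the top of $\QQ_a$ which kills the directions in $D'$ and fixes all the others. Since $\alpha\in G\setminus F$, we have $\pr\alpha=\alpha\notin F_\emptyset=\pr F_I$. If a weight $\beta$ is congruent to $\pm\alpha$ modulo $F_I$, then $\pr\beta$ is congruent to $\pm\alpha$ modulo $F_\emptyset$. So $\pr\beta\neq0$, and hence $\pr\beta=\beta$, as required.

The flats $F_I+\Q\alpha$ are obtained from $G$ by adding or removing directions in $D'$. So all members of a block determine the same block, and the blocks partition the pairs under consideration. Moreover $F_{D'}+\Q\alpha$ is the top of $\QQ_a$, so that
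\begin{equation}\label{eq:top}
\dim F_{D'}\geq s-1>i .
\end{equation}

Label the block by $(a,\dim F_\emptyset,\delta)$, where $\delta=1$ if $\chi=0$ and $\delta=0$ otherwise. We claim that a component $A(F,\chi)\to A(F',\chi')$ of the differential either stays within a block or strictly increases the label lexicographically. We have $G\subseteq G'$, so $a\leq a'$. If $a=a'$, then $F_\emptyset\subseteq F'_\emptyset$. If these are also equal, then $F'=F+x$ with $x\in D$. When $x\in D'$ the two pairs lie in the same block. When $x\notin D'$ we have $G=F'$, so $\chi\neq0$ and $\chi'=0$. This proves the claim.

Hence $A^\bullet$ has a finite filtration whose subquotients are the complexes of the individual blocks. It suffices to prove that each of these is exact in degree $i$.

\emph{Step 3: exactness for a block.} Write $A_I=A(F_I,\chi_I)$ whenever $\dim F_I\leq i+1$. We may compute the colimits using only covers for which $T_{F_I}=T_{F_\emptyset}\times\prod_{x\in I}T_x$ for all $I$. Since the $x\in I$ are coloops of $F_I$,
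\[
N_{F_I}=N_{F_\emptyset}\wedge\bigwedge_{x\in I}\bigl(S^1\wedge S(V(x))_+\bigr),
\]
where $S(V(x))$ is the unit sphere. Therefore
\[
A_I=\colim\pi_{j+i-\dim F_\emptyset}\Map\Bigl(N_{F_\emptyset}\wedge\bigl(\textstyle\prod_{x\in I}S(V(x))\bigr)_+,\,BC_{F_I,\chi_I}\Bigr)^{hT_{F_I}} .
\]
Up to sign, the component of the differential from $A_I$ to $A_{I\cup\{x\}}$ is the map $d_x$ induced by $S(V(x))\to*$, by $T_x\to1$ and by the inclusion of structure groups.

We define $r_x\colon A_{I\cup\{x\}}\to A_I$ by restricting to the subgroup $T_{F_I}$ and evaluating at a chosen point of $S(V(x))$. If $\chi\neq0$, the two structure groups are equal by Step 2. If $\chi=0$, then as a representation of $T_{F_I}$ the space $cV_{F_{I\cup\{x\}}}$ is the sum of $cV_{F_I}$ and a trivial representation. As $V_{F_I}$ already has a trivial summand, the inclusion of structure groups induces an isomorphism in the colimit over $c$, and we compose with its inverse.

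By construction $r_xd_x=1$, and the maps $d_x,r_x$ commute with $d_y,r_y$ for $y\neq x$. Put $A_I^\circ=\bigcap_{x\in I}\ker r_x\subseteq A_I$. Then the maps $d_x$ induce decompositions
\[
A_I=\bigoplus_{I'\subseteq I}A^\circ_{I'} .
\]
So the complex of the block is a direct sum over $I'$ of complexes which have the group $A^\circ_{I'}$ at each $I\supseteq I'$, and whose components are $\pm1$.

If such a summand is non-zero in degree $i$, then by \eqref{eq:top} there is an $x\in D'\setminus I'$. By subtracting a coboundary, we can arrange that a given cocycle of degree $i$ vanishes at all $I$ containing $x$. The cocycle condition at $I\cup\{x\}$ then shows that it also vanishes at every $I$ not containing $x$. This proves exactness.
\end{proof}

\subsection{Lifting the framed bordism class}

\begin{proposition}\label{prop:lift}
After replacing $T$ by a cover, there are a multiple $W=cV$, a stable framing $\varphi$ of $\Sigma$, and a map of $\LL^+_{s-5}$-diagrams of spectra
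\[
S^{V\oplus W}\to S^W
\]
whose underlying non-equivariant map at $\top$ is $\pm[\Sigma,\varphi]\in\pi_n^s$.
\end{proposition}

\begin{proof}
Take the cover and the integer $c$ from Proposition \ref{prop:trivial}, and put $\xi=\xi_c$ and $t=s-5$. The isomorphism $\xi\cong W$ over $\widetilde\Sigma_{t+3}$ defines a difference class in $KO^0_T(\Sigma,\Sigma^{<t+3})$. The map $\kappa$ identifies such relative groups with those of $S^V$. So by Corollary \ref{cor:KO} the class vanishes in $KO_T^0(\Sigma,\Sigma^{<t})$. Hence $\xi-W$ has a stable trivialisation over the Borel construction of $\Sigma$ which extends the given one over the Borel construction of $\widetilde\Sigma_t$. Let $\varphi$ be the resulting stable framing of the fibre $\Sigma$.

The isomorphism over $\widetilde\Sigma_t$ gives a $T$-map $\Th(\xi|_{\widetilde\Sigma_t})\to S^W$. Since $\Th(\xi|_{\widetilde\Sigma_t})\to\Th(\xi)$ is an equivalence of $\LL_t$-diagrams, we get a map of $\LL_t$-diagrams $\Th(\xi)\to S^W$. The stable trivialisation gives a map $\Th(\xi)\to S^W$ of spectra with $T$-action, together with a homotopy between the two maps on $\Th(\xi|_{\widetilde\Sigma_t})$. The map $\Th(\xi)^{<t}\to\Th(\xi)$ factors through this last space. So by \eqref{eq:square} these data define a map of $\LL_t^+$-diagrams of spectra $\Th(\xi)\to S^W$.

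Composing with the equivariant collapse onto a tubular neighbourhood of the diagonal in $\Sigma\times\Sigma$, we obtain
\[
\mu\colon\Sigma_+\wedge\Sigma_+\wedge S^{(c-1)V}\to\Th(\tau_\Sigma)\wedge S^{(c-1)V}=\Th(\xi)\to S^W .
\]
The fibre of the augmentation $\epsilon\colon\Sigma_+\to S^0$ in diagrams of spectra is mapped by $\kappa$ equivalently onto $S^V$. This defines a map of diagrams $\iota\colon S^V\to\Sigma_+$. The required map is $\mu\circ(\iota\wedge\iota\wedge1)$.

To identify it, forget the action and regard $\mu$ as a stable map $\Sigma_+\wedge\Sigma_+\to S^n$. This is the Atiyah duality pairing of the framed manifold $(\Sigma,\varphi)$ \cite{At1}. So the Pontryagin--Thom map $\rho\colon S^n\to\Sigma_+$ is dual to the augmentation, that is, $\mu(\rho\wedge1)=\pm\epsilon$. Let $b\colon S^0\to\Sigma_+$ be the base point and let $\theta=\epsilon\rho=[\Sigma,\varphi]$. Then $\rho=\pm\iota+b\theta$, and $\mu(b\wedge\iota)=\pm1$. Since $\epsilon\iota=0$,
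\[
0=\mu(\rho\wedge\iota)=\pm\mu(\iota\wedge\iota)\pm\theta. \qedhere
\]
\end{proof}

\section{Maps between representation spheres}\label{s:maps}

\subsection{The filtration of the underlying class}

\begin{theorem}\label{thm:filtration}
Let $V$ be an $s$-ordinary representation of dimension $n$, let $W=cV$, and let $2\leq t\leq s$. For every map of $\LL_t^+$-diagrams of spectra $S^{V\oplus W}\to S^W$, the underlying class in $\pi_n^s$ has Adams--Novikov filtration at least $t-1$.
\end{theorem}

Let $R$ be the coefficient ring of $MU^{\wedge(u+1)}$ for some $u\geq0$. It is a free $MU^*$-module. For flats $F\subseteq G$, the Thom isomorphism identifies the homotopy groups of
\[
\Map\bigl(S^{V_F\oplus W_F},MU^{\wedge(u+1)}\wedge S^{W_G}\bigr)^{hT_G},
\]
after a shift by $j$, with the submodule
\[
A_{F,G}=e_F^{\,c+1}e_G^{-c}R[[G]]\subseteq R[[\top]][e_\top^{-1}].
\]
The maps obtained by shrinking $F$ or enlarging $G$ are the inclusions. So the normalised cochain complex associated with \eqref{eq:tot} is
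\[
C^q=\prod_{F_0\subsetneq\dots\subsetneq F_q\text{ in }\LL_t^+}A_{F_0,F_q}.
\]

\begin{lemma}\label{lem:acyclic}
The colimit of $H^q(C)$ over the covers of $T$ vanishes for $q\leq t-2$.
\end{lemma}

\begin{proof}
Let $\QQ$ be a set of flats which contains every flat lying between two of its members. Write $C(\QQ)$ for the complex defined by the same formula as $C$, using all chains of flats whose last term lies in $\QQ$. Note that $C(\{G\})$ is isomorphic to the complex $P_G(R)$ of the representation $(c+1)V$, which has the same flats as $V$.

The chains ending in $\top$ form a subcomplex of $C$ isomorphic to $P^t(R)$, again for $(c+1)V$. By Lemma \ref{lem:depth}\,(b) it has no cohomology below degree $t$. The quotient is $C(\LL_t)$. By Proposition \ref{prop:cubes} this has a finite filtration with subquotients $C(\QQ_a\cap\LL_t)$. The kernel of the surjection $C(\QQ_a)\to C(\QQ_a\cap\LL_t)$ is filtered by complexes $C(\{G\})$ with $\dim G\geq t$, so by Lemma \ref{lem:depth}\,(a) it has no cohomology below degree $t$. It therefore suffices to show that $C(\QQ_a)$ has no cohomology below degree $s$, for a cofinal set of covers.

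Write $\QQ_a=\{G_I\mid I\subseteq D\}$, and take a cover with $T_{G_D}=T_{G_\emptyset}\times\prod_{x\in D}T_x$. Then $R[[G_I]]$ is obtained from $R[[G_\emptyset]]$ by adjoining one power series variable $z_x$ for each $x\in I$. The class $e_x$ is a non-empty product of series $[N](z_x)$ with $N\neq0$.

The poset of subflats of $G_D$ is the product of that of $G_\emptyset$ with one copy of $\{0<1\}$ for each $x\in D$. For a graded $MU^*$-module $M$, the three chains $(0)$, $(1)$ and $(0<1)$ in the copy belonging to $x$ give the complex
\[
\Phi_x(M)=\bigl(M\oplus e_xM[[z_x]]\longrightarrow e_x^{-c}M[[z_x]]\bigr)
\]
in degrees $0$ and $1$, whose differential is the difference of the inclusions. By the Eilenberg--Zilber theorem, $C(\QQ_a)$ is quasi-isomorphic to the total complex obtained by applying all the $\Phi_x$, $x\in D$, in turn to $C(\{G_\emptyset\})$.

The terms of $\Phi_x$ are exact functors of $M$, so $\Phi_x$ preserves quasi-isomorphisms. Its differential is isomorphic to
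\[
M\oplus M[[z_x]]\to M[[z_x]],\qquad(m,m')\mapsto e_x^{\,c}(m-e_xm').
\]
If $M$ is Landweber flat, this map is pure, because multiplication by $e_x$ is pure and $e_x$ has no constant term. Thus $\Phi_x(M)$ is quasi-isomorphic to a Landweber flat module placed in degree $1$.

By Lemma \ref{lem:depth}\,(a), $C(\{G_\emptyset\})$ is quasi-isomorphic to a Landweber flat module placed in degree $\dim G_\emptyset$. Hence the cohomology of $C(\QQ_a)$ is concentrated in degree $\dim G_\emptyset+|D|=\dim G_D\geq s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filtration}]
Consider the bicosimplicial spectrum
\[
X^{u,q}=\hocolim_{T'}\prod_{F_0\subseteq\dots\subseteq F_q\text{ in }\LL_t^+}\Map\bigl(S^{V_{F_0}\oplus W_{F_0}},MU^{\wedge(u+1)}\wedge S^{W_{F_q}}\bigr)^{hT'_{F_q}},
\]
where $T'$ runs over the covers of $T$, and let $X^\bullet$ be its diagonal. By \eqref{eq:tot} and the unit of $MU$, the given map defines an element $\gamma\in\pi_0\Tot X^\bullet$.

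The $E_2$-term of the Bousfield--Kan spectral sequence of $X^\bullet$ is the cohomology of the total complex of $\pi_*X^{u,q}$. By Lemma \ref{lem:acyclic}, applied for each $u$, it vanishes in cohomological degrees at most $t-2$. Hence $\gamma$ maps to zero in $\pi_0\Tot_{t-2}X^\bullet$.

Projecting to the constant chains at $\top$ and forgetting the action gives a cosimplicial map $X^\bullet\to S^{-n}\wedge MU^{\wedge(\bullet+1)}$. It sends $\gamma$ to the image of the underlying class. So this class vanishes in $\pi_n\Tot_{t-2}MU^{\wedge(\bullet+1)}$, which means that its Adams--Novikov filtration is at least $t-1$.
\end{proof}

\subsection{The bound on the rank}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Put $s=f+7$, so that $2s-2=2f+12$. Suppose that a torus of rank greater than $(2s-2)k+n/2^{k+1}+3$ acts effectively on $\Sigma$.

By the Borel formula \cite[Chapter XIII]{Bo}, some subtorus of corank at most one has a fixed point. Its tangent representation there is faithful. Choose a $2$-dimensional flat $X$ of this representation and pass to $H_X$. We obtain a torus of rank greater than $(2s-2)k+n/2^{k+1}$ whose fixed set has dimension at least $4$.

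The tangent representation has at most $n/2$ directions. By Lemma \ref{lem:halve} it becomes $s$-ordinary on a further subtorus $T$, and the fixed set can only grow. Now apply Proposition \ref{prop:lift}, and then Theorem \ref{thm:filtration} with $t=s-5$. They give a framing $\varphi$ for which $[\Sigma,\varphi]$ has filtration at least $s-6=f+1$. This contradicts the definition of $f$.

For the last statement take $k=\lfloor\log_2n\rfloor$. Then $n/2^{k+1}<1$, and the other terms of the inequality are integers.
\end{proof}

\section{Appendix: Spheres representing powers of $\beta_1$}

We prove Theorem \ref{thm:lower} by changing the smooth structure on the space of free orbits of a linear action. The construction is a variant of Bredon's \cite{Br1}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Put $m=p^2-p-1$, $a=m+1$ and $r=m-1$, so that $n=2m^2=2+2ar$. The element $\beta_1\in\pi^s_{2m}$ has order $p$, and $\beta_1^m\neq0$ by a theorem of Lee and Ravenel \cite{L-R}.

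Localised at $p$, the suspension spectrum of $\C P^a$ has a summand with one cell in each dimension $2i(p-1)$, $1\leq i\leq p$. The Steenrod operation $P^1$ connects each cell to the next, so consecutive cells are attached by unit multiples of $\alpha_1$. Up to a unit, $\beta_1$ is the $p$-fold Toda bracket $\langle\alpha_1,\dots,\alpha_1\rangle$; see \cite[Chapter 7]{Ra}. So in the cohomotopy Atiyah--Hirzebruch spectral sequence of this summand, $\alpha_1$ on the bottom cell kills $\beta_1$ on the top cell. Hence the stable map $\C P^a_+\to S^{2a}\xrightarrow{\beta_1}S^2$ is null, and $\beta_1$ factors as
\[
S^{2a}\xrightarrow{\ \partial\ }S^1\wedge\C P^{a-1}_+\xrightarrow{\ b\ }S^2 .
\]
Here $\partial$ is the collapse of $S^{2a}$ onto the one-point compactification of $\C^a\setminus0$, followed by the orbit map of the circle action.

Let $T^r$ act linearly on $S^n=(\R^2\times(\C^a)^r)\cup\{\infty\}$, with each circle factor acting by scalars on one copy of $\C^a$. The action on $U=\R^2\times(\C^a\setminus0)^r$ is free. The one-point compactification of $Q=U/T^r$ is $Q^+=S^2\wedge(S^1\wedge\C P^{a-1}_+)^{\wedge r}$. The stable map
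\[
h\colon Q^+\xrightarrow{1\wedge b^{\wedge r}}S^{2m}\xrightarrow{\beta_1}S^0
\]
satisfies $ph=0$, and it pulls back to $\pm\beta_1^m$ along $S^n\to Q^+$.

As $Q^+$ is a suspension, we may regard $h$ as an element of order $p$ in $[Q^+,SG]$. Away from $2$ the group $[Q^+,G/\mathit{Top}]$ is $\widetilde{KO}{}^0(Q^+)[1/2]$ \cite{M-M}. This is torsion-free, because all cells of $Q^+$ other than the base point have the same parity. So the image of $h$ in $[Q^+,G/O]$ lifts to $[Q^+,\mathit{Top}/O]$.

By smoothing theory \cite{K-S}, such a lift gives a smooth structure on $Q$ which is standard outside a compact set. We make the principal bundle $U\to Q$ smooth over the new structure, without changing it outside a compact set. The result is a smooth structure $\Sigma$ on $S^n$ for which the action is smooth. It is classified by the composite $S^n\to Q^+\to\mathit{Top}/O$, so its image in $\pi_n(G/O)$ is that of $\pm\beta_1^m$. This is non-zero, since the image of the $J$-homomorphism has no odd torsion in even degrees. Thus $\Sigma$ is very exotic and $\tor(\Sigma)\geq r=\sqrt{n/2}-1$.
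\end{proof}

\end{document}
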